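\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm1}{Theorem 1}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\shHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
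\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title{Modules over quantized resolutions of symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Ginzburg and Kaledin that, once $\hbar$ is
inverted, the $G$-equivariant coherent modules over a quantization of a
symplectic variety $M$ form the same abelian category as the coherent
modules over a quantization of a projective symplectic resolution of $M/G$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BGNT} Bressler, Gorokhovsky, Nest and Tsygan studied deformations
of a gerbe through its descent data. They assembled the bimodules of a
descent datum into a matrix algebra, and they controlled the gluing by the de
Rham complex of jets modulo functions. Similar devices appear here in a
problem about modules. Ginzburg and Kaledin conjectured
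\cite[Conjecture 1.6]{GK} that, after quantization, the McKay correspondence
of Bridgeland, King and Reid \cite{BKR} for a symplectic quotient becomes an
equivalence of \emph{abelian} categories.

The following theorem, whose proof is completed in Section \ref{sec:main},
establishes this conjecture.

\begin{thm1}
Suppose that $M$ is a smooth quasi-projective symplectic variety, $G$ is a
finite group of symplectic automorphisms of $M$, and $\pi:Y\to X=M/G$ is a
projective symplectic resolution or, more generally, a terminal model. For
every $G$-equivariant quantization $\cq$ of $M$ there exist a quantization
$\ca$ of $Y$ and a $\C((\hbar))$-linear equivalence of abelian categories
\[
\Coh(\ca^\loc)\cong\Coh^G(\cq^\loc).
\]
The same holds with algebroid quantizations in place of sheaves of algebras.
\end{thm1}

We explain the terms used in the statement. Varieties are complex and
irreducible, and sheaves are taken in the Zariski topology. A quantization is
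a formal deformation of the structure sheaf over $\C[[\hbar]]$ in the
direction of the Poisson bracket. The superscript $\loc$ means that $\hbar$
is inverted. We write $\Coh$ for coherent left modules and $\Coh^G$ for
equivariant ones. A terminal model is a projective crepant partial resolution
which is smooth outside codimension four; see Section \ref{ss:quot}. Unlike
symplectic resolutions, terminal models exist for all $M$ and $G$. We do not
consider resolutions which are proper but not projective.

The conjecture asks for one suitable pair $(\cq,\ca)$ when $Y$ is smooth. It
presupposes that $M$ has an equivariant quantization, as is the case if $M$
is affine or projective (Lemma \ref{lem:average}). For other $M$ it is
customary, following Kontsevich \cite{Ko}, to allow algebroid stacks.
Theorem 1 applies to every $\cq$ of either kind. It also shows that the
category attached to $\cq$ is the same for all terminal models of $X$.

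Over the smooth locus of $X$, the sheaf $\ca$ coincides with $\cq^G$. The way
it extends to $Y$ is prescribed by its period. Over each affine open subset
of $X$, this is the period of $\cq$ shifted by $\hbar\lambda$, where
$\lambda$ is an explicit rational combination of exceptional divisors. For
the Hilbert scheme of points on a K3 or abelian surface,
$\lambda=-\frac14[E]$, with $E$ the Hilbert--Chow divisor. The equivalence
identifies $\pi_*$ of a module on $Y$ with the $G$-invariants of the
corresponding module on $M$.

Earlier localization theorems in this direction concern conical
singularities and modules equivariant under the contracting action. Kleinian
singularities were treated by Boyarchenko \cite{Bo}, and Hilbert schemes of
the plane by Gordon and Stafford \cite{GS} and by Kashiwara and Rouquier
\cite{KR}. Braden, Proudfoot and Webster \cite{BPW} proved localization on
any conical symplectic resolution for sufficiently ample periods. Losev has
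obtained much finer results, including localization at generic periods, where
the algebras are simple, and on terminalizations \cite{L3,L4,L5}. When $M$ is
a vector space with a linear action, Theorem 1 is therefore close to known
statements. We know of no earlier case of the conjecture for a singular
projective quotient $M/G$. In general there is no contracting action, $X$ is
not affine, and the period cannot be moved to a generic or ample one. We
borrow the test for localization by Morita contexts from \cite{GS,BPW}, and
the comparison of quantizations along leaves of codimension two from Losev
\cite{L1,L2}.

The plan is as follows. Section \ref{sec:prel} collects background, and
Section \ref{sec:alg} describes algebroid quantizations by descent data. In
Section \ref{sec:mat} we use matrix algebras to prove a localization theorem
which needs no grading. Section \ref{sec:jets} deals with jets, periods and
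derivations. In Section \ref{sec:res} we transfer quantizations and their
isomorphisms from $M$ to $Y$ over affine open subsets of $X$. These results
are assembled in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Quantizations}
A \emph{quantization} of a normal Poisson variety $Z$ is a sheaf $\ca$ of
flat, $\hbar$-adically complete $\C[[\hbar]]$-algebras with an identification
$\ca/\hbar=\co_Z$ under which $\hbar^{-1}[\ ,\ ]$ reduces to the Poisson
bracket. Isomorphisms of quantizations are required to be the identity modulo
$\hbar$. An equivariant quantization carries a lift of the group action on
$\co_Z$.

If $Z$ is affine, $\ca(Z)$ is a noetherian domain. In this case Ore
localization recovers $\ca$ from $\ca(Z)$, and it turns any flat complete
deformation of $\co(Z)$ into a sheaf \cite[\S1.3]{BK}. In general, a local
section of $\ca$ which vanishes on a dense open subset is zero.

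\subsection{Coherent modules}
A module over $\ca$ or $\ca^\loc$ is \emph{coherent} if it is locally
finitely presented. On an affine variety, coherent $\ca$-modules have no
higher cohomology and correspond to finitely generated $\ca(Z)$-modules
\cite[Chapter 1]{KS}. Inverting $\hbar$ commutes with cohomology, because $Z$
is noetherian. A \emph{lattice} in an $\ca^\loc$-module is a coherent
$\ca$-submodule which generates it. We write $\Mod B$ for the category of
finitely generated left modules over a ring $B$.

\begin{lemma}\label{lem:basic}
Suppose that $\ca$ is a quantization of $Z$.
\begin{enumerate}
\item Let $\cf$ be a coherent $\ca$-module without $\hbar$-torsion and let
$i>0$. If $H^i(Z;\cf/\hbar)=0$, then $H^i(Z;\cf)=0$. If this holds for $i=1$,
then $\cf(Z)/\hbar=(\cf/\hbar)(Z)$.
\item If $H^1(Z;\co)=0$ and $Z'\subset Z$ is open with $\co(Z')=\co(Z)$, then
$\ca(Z')=\ca(Z)$.
\item Every coherent $\ca^\loc$-module has a lattice.
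\end{enumerate}
\end{lemma}

\begin{proof}
The \v{C}ech complex of $\cf$ for a finite affine cover consists of complete
torsion-free modules, and it reduces to the \v{C}ech complex of $\cf/\hbar$.
Successive approximation gives (1). In (2) both algebras are complete and
torsion-free, and by (1) restriction is bijective modulo $\hbar$.

Lattices exist locally. For (3) it is therefore enough to extend a lattice
$\cf'$ given on an open set $V'$ to $V'\cup V''$, where $V''$ is affine and
carries a lattice $\cf''$. On $V'\cap V''$ we have
$\hbar^a\cf''\subset\cf'\subset\hbar^{-a}\cf''$ for some $a$. Take the
sections of $\hbar^{-a}\cf''$ whose restrictions to $V'\cap V''$ lie in
$\cf'$. Modulo $\hbar^a\cf''$ they form a quasi-coherent, hence coherent,
submodule of $\hbar^{-a}\cf''/\hbar^a\cf''$. So they form a lattice on $V''$,
which agrees with $\cf'$ on the overlap.
\end{proof}

By (3), $\Coh(\ca^\loc)\cong\Mod\ca(Z)^\loc$ when $Z$ is affine.

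\subsection{Symplectic quotients}\label{ss:quot}
We fix $M$ and $G$ as in Theorem 1, with $\dim M=2n$, and denote all
symplectic forms by $\omega$. Let $p:M\to X$ be the quotient map. The set
$\Sigma\subset M$ of points with nontrivial stabilizer has codimension at
least two, and $X^\circ=(M\setminus\Sigma)/G$ is the smooth locus of $X$.

\begin{definition}
A \emph{terminal model} of $X$ is a projective birational morphism
$\pi:Y\to X$ such that $Y$ is normal, its singular locus has codimension at
least four, and $\omega$ extends from $X^\circ$ to a symplectic form on
$Y^\reg$.
\end{definition}

Terminal models exist; see \cite[\S2.1]{L2}. We fix one. The map $\pi$ is
crepant, so it is an isomorphism over $X^\circ$, and $Y$ has rational,
in particular Cohen--Macaulay, singularities. For $U\subset X$ open and
nonempty put
\[
U^\circ=U\cap X^\circ,\qquad M_U=p^{-1}(U),\qquad
M_U^\circ=M_U\setminus\Sigma,\qquad Y_U=\pi^{-1}(U).
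\]
If $U$ is affine, then $\co(Y_U)=\co(U^\circ)=\co(U)$, and
\begin{equation}\label{eq:vanish}
H^i(Y_U;\co)=0\quad(i>0),\qquad H^1(Y_U^\reg;\co)=H^2(Y_U^\reg;\co)=0,
\end{equation}
as in \cite[\S2.1]{L2}. Likewise $H^1(V^\reg;\co)=0$ for every affine open
$V\subset Y$. By Lemma \ref{lem:basic}, restriction and direct image thus
identify quantizations of $Y_U$, and their isomorphisms, with those of
$Y_U^\reg$. We use this identification without comment.

Since $\Sigma$ has codimension at least two,
\begin{equation}\label{eq:top}
H^i(M_U;\C)=H^i(M_U^\circ;\C),\qquad
H^i(U;\C)=H^i(M_U;\C)^G=H^i(U^\circ;\C)
\end{equation}
for $i\le2$. An equivariant quantization $\cq$ of $M_U$ determines the
quantization $\cq^\circ=(p_*\cq)^G|_{U^\circ}$ of $U^\circ$.

\begin{lemma}\label{lem:simple}
Suppose that $U$ is affine and $\cq$ is an equivariant quantization of $M_U$.
Put $Q=\cq(M_U)$ and $B=Q^G$. Then $B^\loc$ is simple and has finite global
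dimension. The functor of invariants
$\Mod(Q^\loc\#G)\to\Mod B^\loc$ is an equivalence, with inverse
$Q^\loc\otimes_{B^\loc}(-)$.
\end{lemma}

\begin{proof}
Let $I$ be a nonzero ideal of $Q^\loc$. The image of $I\cap Q$ in $\co(M_U)$
is a nonzero Poisson ideal, so it is the unit ideal. Hence $I\cap Q$ contains
a unit, and $Q^\loc$ is simple.

Suppose that $g\in G$ acts on $Q^\loc$ as conjugation by $u$. We may assume
that $u\in Q\setminus\hbar Q$. Reducing $ua=g(a)u$ modulo $\hbar$ shows that
$g=1$. Thus $G$ acts by outer automorphisms, and $Q^\loc\#G$ is simple. Since
$Q/\hbar$ is regular and $\hbar$ lies in the radical, $Q$ has finite global
dimension, and so does $Q^\loc\#G$. For these ring-theoretic facts see
\cite[Chapter 7]{MR}.

By simplicity, $e=|G|^{-1}\sum_g g$ generates the unit ideal. Therefore
$Q^\loc\#G$ is Morita equivalent to $e(Q^\loc\#G)e=B^\loc$ by means of the
stated functors.
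\end{proof}

\section{Algebroid stacks}\label{sec:alg}

This section fixes the meaning of the last sentence of Theorem 1. We present
algebroid stacks by descent data, as in \cite[\S4.2]{BGNT}, with the
bimodules trivialized.

\subsection{Descent data}
Let $Z$ be $M$ or $Y$, and let $\{U_i\}$ be a finite affine cover of $X$. The
intersections $U_{ij}$, $U_{ijk}$, \dots\ are affine. Denote their preimages
in $Z$ by $Z_i$, $Z_{ij}$, and so on.

\begin{definition}
An \emph{algebroid quantization} of $Z$ consists of quantizations $\ca_i$ of
$Z_i$, isomorphisms $\phi_{ij}:\ca_j\to\ca_i$ over $Z_{ij}$, and units
$a_{ijk}\in\ca_i(Z_{ijk})$, such that
\begin{equation}\label{eq:descent}
\phi_{ij}\phi_{jk}=\Ad(a_{ijk})\,\phi_{ik},\qquad
a_{ijk}\,a_{ikl}=\phi_{ij}(a_{jkl})\,a_{ijl}.
\end{equation}
For $Z=M$ it is \emph{equivariant} if the $\ca_i$ and $\phi_{ij}$ are
equivariant and the $a_{ijk}$ are invariant.
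\end{definition}

Quantizations by sheaves of algebras correspond to $a_{ijk}=1$. We do not
require that $a_{ijk}\equiv1$ modulo $\hbar$, so deformations of nontrivial
$\co^\times$-gerbes pulled back from $X$ are included.

\subsection{Modules}
An object of $\Coh(\ca^\loc)$ consists of coherent $\ca_i^\loc$-modules
$\cf_i$ and $\phi_{ij}$-semilinear isomorphisms $\tau_{ij}:\cf_j\to\cf_i$
over $Z_{ij}$ satisfying
\begin{equation}\label{eq:module}
\tau_{ij}\tau_{jk}=a_{ijk}\,\tau_{ik}.
\end{equation}
Morphisms are collections of linear maps commuting with the $\tau_{ij}$. In
$\Coh^G$ all modules and maps are equivariant.

\section{Matrix algebras and localization}\label{sec:mat}

Throughout this section $Z\to\Spec R$ is a projective birational morphism of
normal varieties with $H^i(Z;\co)=0$ for $i>0$, and $\ca$ is a quantization
of $Z$. We put $B=\ca(Z)$. By Lemma \ref{lem:basic} we have $B/\hbar=R$, so
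$B$ is a noetherian domain.

\begin{thm}\label{thm:loc}
Suppose that $B^\loc$ is simple and has finite global dimension. Then the
functor of global sections $\Coh(\ca^\loc)\to\Mod B^\loc$ is an equivalence,
with inverse $\ca^\loc\otimes_{B^\loc}(-)$.
\end{thm}

The proof occupies the remainder of the section, and we keep these hypotheses
on $B^\loc$ in force.

\subsection{The matrix algebra of a line bundle}
Let $H$ be a globally generated line bundle on $Z$ with $H^1(Z;H)=0$. The
obstructions to lifting transition functions order by order in $\hbar$ lie in
$H^2(Z;\co)=0$. So there is a locally free left $\ca$-module $\cl$ of rank
one with $\cl/\hbar=H^{-1}$. Put $\cl_0=\ca$, $\cl_1=\cl$ and
\[
\ca_{ij}=\shHom_\ca(\cl_i,\cl_j),\qquad B_{ij}=\ca_{ij}(Z),\qquad i,j=0,1.
\]
We compose homomorphisms from left to right, which gives products
$\ca_{ij}\times\ca_{jk}\to\ca_{ik}$. Thus $\bigoplus\ca_{ij}$ is a sheaf of
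matrix algebras as in \cite[\S5]{BGNT}, with $\ca_{00}=\ca$ and
$\ca_{01}=\cl$.

Lemma \ref{lem:basic} gives $B_{11}/\hbar=R$ and $B_{10}/\hbar=H^0(Z;H)$. The
left action of $B_{11}$ and the right action of $B$ on $B_{10}$ both reduce
to the usual action of $R$. In particular $B_{10}$ is a finitely generated
right $B$-module.

\begin{lemma}\label{lem:dual}
The sections in $B_{10}$ generate the right $\ca$-module $\ca_{10}$. Left
multiplication defines an isomorphism $B_{01}\to\Hom_B(B_{10},B)$.
\end{lemma}

\begin{proof}
Consider the map $B_{10}\otimes_B\ca\to\ca_{10}$ of coherent right modules.
Its reduction $H^0(Z;H)\otimes_R\co\to H$ is surjective, and it is bijective
on the dense open set where $Z\to\Spec R$ is an isomorphism. Since $\ca_{10}$
has no $\hbar$-torsion, Nakayama's lemma gives the same two properties for
the map itself. Its kernel is therefore killed by every homomorphism to
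$\ca$. Hence
\[
\Hom_B(B_{10},B)=\Hom_\ca(B_{10}\otimes_B\ca,\ca)=\Hom_\ca(\ca_{10},\ca)
=B_{01}.\qedhere
\]
\end{proof}

\subsection{Projectivity}

\begin{lemma}\label{lem:proj}
The right $B^\loc$-module $B_{10}^\loc$ is projective.
\end{lemma}

\begin{proof}
Fix $i>0$ and let $E=\Ext^i_B(B_{10},B)$. This is a $(B,B_{11})$-bimodule. It
is finitely generated over $B$, hence $\hbar$-adically complete. Since
$B_{10}$ has no $\hbar$-torsion, there is an embedding
\[
E/\hbar E\hookrightarrow\Ext^i_B(B_{10},R)=\Ext^i_R(B_{10}/\hbar,R).
\]
On the right, $B_{11}$ acts through the usual action of $R$. So $E/\hbar E$
is finitely generated over $B_{11}$, and by completeness so is $E$. Choose
generators $e_1,\dots,e_r$ of $E$ over $B_{11}$.

Let $K$ be the skew field of fractions of $B$. It is flat over $B$ on both
sides, so
\[
K\otimes_BE=\Ext^i_K(B_{10}\otimes_BK,K)=0.
\]
Thus each $e_\nu$ has nonzero left annihilator in $B$. In a noetherian domain
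finitely many nonzero left ideals have nonzero intersection. Hence some
$b\neq0$ kills all the $e_\nu$, and then $bE=0$. The annihilator of $E^\loc$
is now a nonzero two-sided ideal of $B^\loc$, so $E^\loc=0$.

We have shown that $\Ext^i_{B^\loc}(B_{10}^\loc,B^\loc)=0$ for all $i>0$. A
finitely generated module of finite projective dimension with this property
is projective.
\end{proof}

\begin{prop}\label{prop:summand}
Each of the modules $\ca^\loc$ and $\cl^\loc$ is a direct summand of a finite
direct sum of copies of the other.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:dual} and \ref{lem:proj} there is a dual basis, that is,
finitely many $f_\nu\in B_{10}^\loc$ and $s_\nu\in B_{01}^\loc$ such that
$\sum f_\nu s_\nu f=f$ for all $f\in B_{10}$. These $f$ generate $\ca_{10}$,
on which $\ca_{11}$ acts faithfully. Therefore $\sum f_\nu s_\nu=1$ in
$B_{11}^\loc$. This factors the identity of $\cl^\loc$ through a finite free
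module.

Squaring the last identity gives $\sum f_\nu(s_\nu f_\mu)s_\mu=1$. So the
two-sided ideal $B_{01}^\loc B_{10}^\loc$ of $B^\loc$ is nonzero, and it
contains $1$ by simplicity. This factors the identity of $\ca^\loc$ through a
finite sum of copies of $\cl^\loc$.
\end{proof}

\subsection{Acyclicity and generation}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $\cf$ be a lattice in a coherent $\ca^\loc$-module. Take for $H$ a power
of an ample line bundle so high that both $H$ and $H\otimes\cf/\hbar$ are
globally generated and have no higher cohomology. The coherent
$\ca_{11}$-module $\shHom_\ca(\cl,\cf)$ has no $\hbar$-torsion and reduces to
$H\otimes\cf/\hbar$. By Lemma \ref{lem:basic} it has no higher cohomology,
and every global section of its reduction lifts. By Nakayama's lemma, $\cf$
is therefore a quotient of a finite sum of copies of $\cl$.

Now apply Proposition \ref{prop:summand}. The sheaf $\cf^\loc$ is a direct
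summand of a finite sum of copies of $\shHom_\ca(\cl,\cf)^\loc$, so it has no
higher cohomology. Moreover, $\cf^\loc$ is a quotient of a finite free
$\ca^\loc$-module.

Thus the functor of global sections is exact on $\Coh(\ca^\loc)$, and every
object has a finite presentation by free modules on all of $Z$. The unit and
counit of the adjunction with $\ca^\loc\otimes_{B^\loc}(-)$ are isomorphisms
on finite free modules. By right exactness they are isomorphisms in general.
\end{proof}

\section{Jets}\label{sec:jets}

In this section $Z$ is a smooth symplectic variety. We recall how jets
classify its quantizations, and we use them to describe derivations.

\subsection{Periods}
The jets of a quantization $\ca$ form a bundle $\cj(\ca)$ of formal Weyl
algebras with a flat connection. Its de Rham complex is a resolution of
$\ca$; see \cite[\S\S1--3]{BK}. By pulling back this bundle one pulls back
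quantizations and their isomorphisms along \'etale symplectic maps. In the
same way one obtains a quantization $\ca^\an$ of the associated complex
manifold.

The connection acts by derivations, and the obstruction to lifting it to the
central extension of the derivations by scalars defines the \emph{period}
\[
\Per(\ca)\in[\omega]+\hbar H^2(Z;\C)[[\hbar]].
\]
It is compatible with \'etale pull-back and with passage to $\ca^\an$, and it
is additive for exterior products. We identify algebraic de Rham cohomology
with $H^\bullet(Z;\C)$, normalizing divisor classes by $d\log$.

\begin{thm}[Bezrukavnikov--Kaledin {\cite[Theorem 1.8]{BK}}, Nest--Tsygan
\cite{NT}]\label{thm:period}
\
\begin{enumerate}
\item If $H^1(Z;\co)=H^2(Z;\co)=0$, then $\Per$ is a bijection from
isomorphism classes of quantizations to
$[\omega]+\hbar H^2(Z;\C)[[\hbar]]$.
\item On a complex symplectic manifold with $H^1(\co^\an)=H^2(\co^\an)=0$,
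two quantizations with the same period are isomorphic.
\item Suppose that $Z$ is affine or projective, and let $P$ be a projection
of $H^2(Z;\C)$ onto the kernel of $H^2(Z;\C)\to H^2(Z;\co)$. Up to
isomorphism there is exactly one quantization with
$P(\Per(\ca))=P([\omega])$.
\end{enumerate}
\end{thm}

In (2), quantizations are understood to be locally given by bidifferential
operators, as $\ca^\an$ is.

\subsection{Derivations}
Let $\Der(\ca)$ denote the $\C[[\hbar]]$-linear derivations of the sheaf
$\ca$. Then $\Aut(\ca)=\exp(\hbar\Der(\ca))$.

\begin{lemma}\label{lem:der}
There is an exact sequence, compatible with restriction to open subsets,
\[
\ca(Z)\xrightarrow{\ \hbar^{-1}\ad\ }\Der(\ca)\longrightarrow
H^1(Z;\C)[[\hbar]]\longrightarrow H^1(Z;\ca).
\]
\end{lemma}

\begin{proof}
The formal Weyl algebra has center $\C[[\hbar]]$, and all its continuous
derivations have the form $\hbar^{-1}\ad a$. So the bundle of fiberwise
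derivations of $\cj(\ca)$ is $\cj(\ca)/\co[[\hbar]]$. Its flat sections are
the derivations of $\ca$. Now take the long exact sequence of de Rham
cohomology for
\[
0\to\co[[\hbar]]\to\cj(\ca)\to\cj(\ca)/\co[[\hbar]]\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:average}
Suppose that a finite group $G$ acts on $Z$ preserving $\omega$. Two
equivariant quantizations which are isomorphic are equivariantly isomorphic.
If $Z$ is affine or projective, an equivariant quantization exists.
\end{lemma}

\begin{proof}
The group $\Aut(\ca)$ is complete with respect to the normal subgroups
$\exp(\hbar^k\Der(\ca))$. The successive quotients are complex vector spaces,
on which $H^1(G;-)$ and $H^2(G;-)$ vanish. Hence every $G$-equivariant
$\Aut(\ca)$-torsor has a fixed point, and every extension of $G$ by
$\Aut(\ca)$ preserving this filtration splits.

The first fact, applied to the torsor of isomorphisms, proves the first
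assertion. For the second, choose $P$ in Theorem \ref{thm:period}(3) to be
equivariant. The resulting $\ca$ satisfies $g^*\ca\cong\ca$ for all $g$. So
the lifts of elements of $G$ to $\ca$ form an extension of $G$ by
$\Aut(\ca)$, and a splitting makes $\ca$ equivariant.
\end{proof}

\section{Quantizations of the resolution}\label{sec:res}

We return to the setting of Section \ref{ss:quot}. Our aim is to extend
$\cq^\circ$ from $U^\circ$ to $Y_U$ in a way that respects isomorphisms.

\subsection{Kleinian singularities}
Let $\Gamma\subset SL_2(\C)$ be finite and let $S\to\C^2/\Gamma$ be the
minimal resolution. For an exceptional curve $C$, let $m_C$ be its
multiplicity in the fundamental cycle. Define $\lambda_\Gamma\in H^2(S;\C)$
by $\langle\lambda_\Gamma,C\rangle=m_C/|\Gamma|$. The intersection matrix is
nondegenerate, so
\[
\lambda_\Gamma=\sum_Ca_C[C]
\]
for unique rational numbers $a_C$. They depend only on the Dynkin diagram and
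the vertex $C$, and they are invariant under automorphisms of the diagram.

The next statement is the case of zero parameter in the identification of
spherical symplectic reflection algebras with quantum Hamiltonian reductions.
It is due to Holland \cite{Ho}, and the period was determined by Losev
\cite[\S\S5.4, 6.2]{L1}.

\begin{thm}\label{thm:klein}
Let $\cd$ be the quantization of $S$ with period $\hbar\lambda_\Gamma$. As a
deformation of $\co(\C^2)^\Gamma$, the algebra $\cd(S)$ is isomorphic to the
algebra of $\Gamma$-invariants in the Moyal quantization of $\C^2$.
\end{thm}

By Ore localization, the pull-back of $\cd$ to $\C^2\setminus0$ is therefore
the Moyal quantization. Of the formula for $\lambda_\Gamma$, the proof below
uses only the invariance under diagram automorphisms.

\subsection{Leaves of codimension two}\label{ss:leaves}
Let $\Sigma_2\subset\Sigma$ consist of the points $m$ whose stabilizer fixes
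a subspace of codimension two in $T_mM$. This set is open in $\Sigma$ and
smooth, and $\Sigma\setminus\Sigma_2$ has codimension at least four in $M$.

Let $m\in\Sigma_2$ have stabilizer $\Gamma$. By the equivariant Darboux
theorem, $m$ has arbitrarily small analytic neighborhoods of the form
$D\times D'$. Here $D\subset\C^2$ is a ball on which
$\Gamma\subset SL_2(\C)$ acts linearly, and $D'\subset\C^{2n-2}$ is a
polydisc with trivial action. Then $O=(D/\Gamma)\times D'$ is a contractible
Stein neighborhood of $p(m)$. Let $S_D\subset S$ be the preimage of
$D/\Gamma$.

\begin{lemma}\label{lem:product}
There is a symplectic isomorphism $\pi^{-1}(O)\cong S_D\times D'$ over $O$.
\end{lemma}

\begin{proof}
Pull the coordinates on $D'$ back to $\pi^{-1}(O)$. Their Hamiltonian vector
fields commute and lift a basis of constant vector fields on $D'$. Since
$\pi$ is proper, their flows give an isomorphism
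$\pi^{-1}(O)\cong S'\times D'$, with $S'$ a normal surface over $D/\Gamma$. A
singular point of $S'$ would make $Y$ singular in codimension two, so $S'$ is
smooth. The map $S'\to D/\Gamma$ is proper, bimeromorphic and crepant, hence
it is the minimal resolution. The symplectic forms agree on a dense open set,
and so everywhere.
\end{proof}

Assign the number $a_C$ to the points of $C\times D'$ which lie on no other
exceptional component. By the invariance of the $a_C$, this assignment does
not depend on the chart. It is locally constant on a dense Zariski open
subset of each irreducible exceptional divisor $E$ meeting
$\pi^{-1}(p(\Sigma_2))$. So it has a single value $a_E$ on $E$. Put
\[
\lambda=\sum_Ea_E[E]\in H^2(Y^\reg;\C).
\]
This class vanishes on $X^\circ$, and on each $\pi^{-1}(O)$ it is the
pull-back of $\lambda_\Gamma$.

\subsection{Transfer of quantizations}
Suppose that $U\subset X$ is affine and $\cq$ is an equivariant quantization
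of $M_U$. Its period is invariant, so by \eqref{eq:top} we have
$\Per(\cq)=[\omega]+p^*\beta$ for a unique
$\beta\in\hbar H^2(U;\C)[[\hbar]]$. By \eqref{eq:vanish} and Theorem
\ref{thm:period}(1), there is a quantization $\ca$ of $Y_U$, unique up to
isomorphism, whose period on $Y_U^\reg$ is
\begin{equation}\label{eq:period}
\Per(\ca)=[\omega]+\pi^*\beta+\hbar\lambda.
\end{equation}

\begin{prop}\label{prop:transfer}
The quantizations $\ca|_{U^\circ}$ and $\cq^\circ$ are isomorphic.
\end{prop}

\begin{proof}
Let $\cq'$ be the pull-back of $\ca|_{U^\circ}$ to $M_U^\circ$. It is
equivariant. We show that it extends to $M_U$, and then that the extension is
$\cq$.

\emph{Step 1: the analytic picture.} Let $m\in\Sigma_2\cap M_U$, and choose a
chart as in Section \ref{ss:leaves} inside $M_U$. We compare two
quantizations of $\pi^{-1}(O)=S_D\times D'$. The first is $\ca^\an$. The
second is the exterior product of $\cd^\an$ with the Moyal quantization of
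$D'$. Since $O$ is contractible, $\pi^*\beta$ restricts to zero, and both
have period $[\omega]+\hbar\lambda_\Gamma$. Since $O$ is Stein with rational
singularities, $\co^\an$ has no higher cohomology on $\pi^{-1}(O)$. By
Theorem \ref{thm:period}(2) the two quantizations are isomorphic.

By Theorem \ref{thm:klein}, $(\cq')^\an$ is thus isomorphic to the Moyal
quantization on $W=(D\setminus0)\times D'$. In particular, it is isomorphic
there to $\co^\an[[\hbar]]$ as a sheaf of $\C[[\hbar]]$-modules.

\emph{Step 2: extension across $\Sigma$.} Let $s$ be a section of
$\cq'/\hbar^k$ over $M_U^\circ$. The obstruction to lifting it to
$\cq'/\hbar^{k+1}$ is a class
\[
\delta(s)\in H^1(M_U^\circ;\co)=H^2_\Sigma(M_U;\co).
\]
By Step 1 its image in $H^1(W;\co^\an)$ is zero, for every
$m\in\Sigma_2\cap M_U$.

This forces $\delta(s)=0$. Indeed, $\Sigma\setminus\Sigma_2$ has codimension
greater than two in the smooth variety $M$. So $\delta(s)$ is determined by
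its germs in the local cohomology sheaf $\mathcal H^2_\Sigma(\co)$ at the
points $m\in\Sigma_2$. By faithful flatness, the stalk at $m$ embeds into its
tensor product with $\co^\an_m$. If $u,v$ are coordinates on $D$, that tensor
product consists of the finite sums $\sum_{a,b>0}f_{ab}\,u^{-a}v^{-b}$, where
the $f_{ab}$ are germs on $D'$. These embed into the stalk of
$\mathcal H^2_\Sigma(\co^\an)$, which consists of Laurent series of the same
form.

It follows that $Q'=\cq'(M_U^\circ)$ surjects onto
$\co(M_U^\circ)=\co(M_U)$. Hence $Q'$ is a flat complete deformation of
$\co(M_U)$ with an action of $G$. Its Ore localization is an equivariant
quantization $\widetilde\cq$ of $M_U$ which extends $\cq'$.

\emph{Step 3: identification.} Since $\lambda$ vanishes on $U^\circ$, the
period of $\widetilde\cq$ restricts on $M_U^\circ$ to $[\omega]+p^*\beta$. By
\eqref{eq:top}, $\Per(\widetilde\cq)=\Per(\cq)$. As $M_U$ is affine, Theorem
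\ref{thm:period}(1) and Lemma \ref{lem:average} give an equivariant
isomorphism $\widetilde\cq\cong\cq$. Taking invariants over $U^\circ$
completes the proof.
\end{proof}

\subsection{Transfer of isomorphisms}

\begin{prop}\label{prop:iso}
Suppose that $U$ is affine and that $\ca$, $\ca'$ are quantizations of $Y_U$
with the same period. Then every isomorphism
$\ca|_{U^\circ}\to\ca'|_{U^\circ}$ extends uniquely to $Y_U$.
\end{prop}

\begin{proof}
Uniqueness holds because $U^\circ$ is dense. By Theorem \ref{thm:period}(1)
we may assume that $\ca'=\ca$. Automorphisms are exponentials of derivations,
so it suffices to extend a derivation $\xi$ of $\ca|_{U^\circ}$ to
$N=Y_U^\reg$.

Lemma \ref{lem:der} attaches to $\xi$ a class in $H^1(U^\circ;\C)[[\hbar]]$.
By \eqref{eq:top} this class comes from $U$, and hence it extends to $N$. By
\eqref{eq:vanish} and Lemma \ref{lem:basic} we have $H^1(N;\ca)=0$, so the
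extended class is that of a derivation $\xi'$ of $\ca|_N$. Then
$\xi-\xi'|_{U^\circ}=\hbar^{-1}\ad a$ for some $a\in\ca(U^\circ)$. Finally,
$\ca(U^\circ)=\ca(N)$ by Lemma \ref{lem:basic}(2). Thus
$\xi'+\hbar^{-1}\ad a$ is the required extension.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We can now prove the theorem announced in the introduction, which we restate
in the notation of Section \ref{ss:quot}.

\begin{thm1}
Suppose that $\pi:Y\to M/G$ is a terminal model, for instance a projective
symplectic resolution. For every $G$-equivariant quantization $\cq$ of $M$
there exist a quantization $\ca$ of $Y$ and a $\C((\hbar))$-linear
equivalence of abelian categories
\[
\Coh(\ca^\loc)\cong\Coh^G(\cq^\loc).
\]
The same holds with algebroid quantizations in place of sheaves of algebras.
\end{thm1}

\begin{proof}
Present $\cq$ by a descent datum $(\cq_i,\phi_{ij},a_{ijk})$ on an affine
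cover $\{U_i\}$ of $X$. If $\cq$ is a sheaf of algebras, take all
$a_{ijk}=1$.

We first construct $\ca$. Let $\ca_i$ be the quantization of $Y_{U_i}$
attached to $\cq_i$ by \eqref{eq:period}. Using Proposition
\ref{prop:transfer}, identify $\ca_i|_{U_i^\circ}$ with $\cq_i^\circ$. For an
affine open $U\subset U_i$, Lemma \ref{lem:basic}(2) gives
\[
\ca_i(Y_U)=\cq_i^\circ(U^\circ)=\cq_i(M_U)^G.
\]
Denote this algebra by $B_i(U)$. In particular, $a_{ijk}\in B_i(U_{ijk})$ is
a unit of $\ca_i$ over $Y_{U_{ijk}}$.

Over $U_{ij}$ the quantizations $\cq_i$ and $\cq_j$ have the same period,
since they are isomorphic. By \eqref{eq:period} the same is true of $\ca_i$
and $\ca_j$. By Proposition \ref{prop:iso}, the isomorphism
$\cq_j^\circ\to\cq_i^\circ$ induced by $\phi_{ij}$ extends to an isomorphism
$\psi_{ij}:\ca_j\to\ca_i$ over $Y_{U_{ij}}$. The identities
\eqref{eq:descent} for $(\psi_{ij},a_{ijk})$ hold over $X^\circ$, and hence
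everywhere. So $\ca=(\ca_i,\psi_{ij},a_{ijk})$ is an algebroid quantization
of $Y$. It is a sheaf of algebras if $\cq$ is.

Next we compare modules. For an affine open $U\subset U_i$ there are
equivalences
\begin{align}
\Coh(\ca_i^\loc|_{Y_U})&\cong\Mod B_i(U)^\loc\label{eq:one}\\
&\cong\Mod\bigl(\cq_i(M_U)^\loc\#G\bigr)\label{eq:two}\\
&\cong\Coh^G(\cq_i^\loc|_{M_U}).\label{eq:three}
\end{align}
The equivalence \eqref{eq:one} is Theorem \ref{thm:loc}, whose hypotheses are
supplied by \eqref{eq:vanish} and Lemma \ref{lem:simple}. The equivalence
\eqref{eq:two} is the Morita equivalence of Lemma \ref{lem:simple}, and
\eqref{eq:three} holds because $M_U$ is affine.

Under these equivalences a $B_i(U)^\loc$-module $P$ corresponds to
$\ca_i\otimes_{B_i(U)}P$ on $Y_U$ and to $\cq_i\otimes_{B_i(U)}P$ on $M_U$.
On both sides, restriction to a smaller affine open set $U'$ therefore
corresponds to $B_i(U')\otimes_{B_i(U)}(-)$. The module $P$ is recovered as
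the global sections on $Y_U$, and as the invariant global sections on $M_U$.
So semilinear isomorphisms on either side correspond to semilinear
isomorphisms of the modules $P$, and the action of $a_{ijk}$ corresponds to
its action on $P$.

It follows that $\Coh(\ca^\loc)$ and $\Coh^G(\cq^\loc)$ are equivalent to one
and the same category. Its objects are collections of modules
$P_i\in\Mod B_i(U_i)^\loc$, together with $\phi_{ij}$-semilinear isomorphisms
\[
\tau_{ij}:B_j(U_{ij})\otimes_{B_j(U_j)}P_j\longrightarrow
B_i(U_{ij})\otimes_{B_i(U_i)}P_i
\]
which satisfy \eqref{eq:module} over $U_{ijk}$. All the functors used are
$\C((\hbar))$-linear, and the theorem is proved.
\end{proof}

\end{document}
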